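\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\Ac{{\mathcal A}}\def\Dc{{\mathcal D}}\def\Ec{{\mathcal E}}
\def\Hc{{\mathcal H}}\def\Kc{{\mathcal K}}\def\Nc{{\mathcal N}}\def\Pc{{\mathcal P}}
\def\eps{\varepsilon}\def\vt{\vartheta}
\allowdisplaybreaks

\title{The exact rate of convergence to the limiting random analytic function of the circular ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chhaibi, Najnudel and Nikeghbali proved that the microscopic characteristic polynomial of an $n\times n$ Haar unitary matrix converges to a random entire function. We find the exact speed of this convergence, for the CUE and for every circular $\beta$-ensemble. The expectation of any bounded Lipschitz functional has a complete asymptotic expansion in powers of $n^{-2}$, and we compute the first correction. It follows that the Wasserstein distance to the limit is exactly of order $n^{-2}$, and that the gap probabilities satisfy, for all $\beta>0$, a relation proposed by Forrester and Shen. We also obtain a coupling in which the convergence is almost surely faster than any power of $n$.
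\end{abstract}

\section{Introduction}

Since the work of Keating and Snaith \cite{KS}, characteristic polynomials of the Circular Unitary Ensemble (CUE) have served as a model for the Riemann zeta function. Chhaibi, Najnudel and Nikeghbali \cite{CNN} showed that, at the scale of the eigenvalue spacing, this model has a limit, now called the stochastic zeta function. A finite height on the critical line corresponds to a finite dimension $n$, so one would like to know how far the polynomial is from its limit (see \cite{BFM}). This paper answers that question.

Fix $\beta>0$, and let $\theta_1,\dots,\theta_n$ be angles with joint density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$. The CUE is the case $\beta=2$. With $Z_n(X)=\prod_j(X-e^{i\theta_j})$, the function studied in \cite{CNN} is
$$\xi_n(z)=\frac{Z_n(e^{2i\pi z/n})}{Z_n(1)}=e^{i\pi z}f_n(\pi z),\qquad\text{where}\quad
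f_n(z)=\prod_{j=1}^n\frac{\sin((x_j-z)/n)}{\sin(x_j/n)},\quad x_j=\frac{n\theta_j}2 .$$
We work with $f_n$, whose zeros $x_j+\pi n\Z$ have mean density $1/\pi$. For the topology of locally uniform convergence, $f_n$ converges in law to
$$f_\infty(z)=\lim_{A\to\infty}\prod_{|y|<A}(1-z/y),$$
where $y$ runs over the $\mathrm{Sine}_\beta$ process of density $1/\pi$. For $\beta=2$ this is the main theorem of \cite{CNN}, where the convergence is made almost sure by means of virtual isometries. For general $\beta$ it is due to Valk\'o and Vir\'ag \cite[Theorems 1 and 3]{VV2}.

Several quantitative results are known. Along virtual isometries, each rescaled eigenangle converges with error $O(n^{-1/3+\eps})$ \cite{MNN}. Valk\'o and Vir\'ag \cite{VV1,VV2} constructed, for all $\beta$, a coupling in which $f_n-f_\infty=O(n^{-1/2}\log^3n)$ on compact sets, almost surely. To our knowledge this is the best available rate for the function, even for $\beta=2$. For statistics of the zeros alone, exact formulas give more at special values of $\beta$. Following \cite{BFM}, Forrester and Shen \cite{FS} obtained expansions in powers of $n^{-2}$ for $\beta=1,2,4$, and for the two-point function when $\beta$ is even. In these cases they expressed the first correction through a second derivative of the limit, and they proposed that this relation holds for every $\beta$.

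To state our results, let $\Pc$ be the set of entire functions $f$ which are real on $\R$, satisfy $f(0)=1$, have only real zeros $y$, and whose logarithmic derivative $m=f'/f$ satisfies $m'(z)=-\sum_y(z-y)^{-2}$. It contains $f_n$ and $f_\infty$. Write $\|f\|_R=\sup_{|z|\le R}|f(z)|$. We consider two kinds of functionals $F$.
\begin{itemize}
\item $F$ is \emph{Lipschitz} if it is a bounded function on the space of entire functions which is Lipschitz for some $\|\cdot\|_R$.
\item $F$ is \emph{local of type $(L,d)$}, with $L,d\ge1$, if it is a bounded Borel function of
$$\Pi_{L,d}f=\big(\text{the zeros of $f$ in }(-L,L);\ m(0),m'(0),\dots,m^{(d-1)}(0)\big),\qquad f\in\Pc .$$
\end{itemize}

\begin{thm}\label{thm:main}
Let $\beta>0$ and let $F$ be Lipschitz or local.

\textup{(i)} There are numbers $a_j(F)$ such that, for every $k\ge1$,
$$\E F(f_n)=\E F(f_\infty)+\sum_{j=1}^{k-1}\frac{a_j(F)}{n^{2j}}+O(n^{-2k}).$$
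The error is uniform over all $F$ with values in $[0,1]$ which are $1$-Lipschitz for a given $\|\cdot\|_R$. If $F$ is local of type $(L,d)$, it is at most $C_{\beta,k,d}L^\kappa n^{-2k}\|F\|_\infty$, where $\kappa$ depends only on $k$.

\textup{(ii)} For $\tau=(c,\lambda)\in\R\times(0,\infty)$, put $f^\tau(z)=e^{cz}f(\lambda z)$ and $u_F(\tau)=\E F(f_\infty^\tau)$. Then $u_F$ and its distributional Laplacian $\nabla^2u_F=(\partial_c^2+\partial_\lambda^2)u_F$ are continuous functions, and
$$a_1(F)=-\frac1{6\beta}\,\nabla^2u_F(0,1).$$
\end{thm}

Let $W_R(f_n,f_\infty)$ be the infimum of $\E\min(1,\|f_n-f_\infty\|_R)$ over all couplings. We truncate at $1$ because $\|f_n\|_R$ has no first moment.

\begin{corollary}\label{cor}
Let $\beta>0$.

\textup{(a)} For every $R>0$ there are $c,C>0$ such that $cn^{-2}\le W_R(f_n,f_\infty)\le Cn^{-2}$ for large $n$.

\textup{(b)} The total variation distance between the laws of $\Pi_{L,d}f_n$ and $\Pi_{L,d}f_\infty$ is at most $C_{\beta,d}L^\kappa n^{-2}$, where $\kappa$ is universal.

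\textup{(c)} Let $E_n(k;s)$ be the probability that an arc of length $2\pi s/n$ contains exactly $k$ eigenvalues. Its limit $E_\infty(k;s)$ is of class $C^2$ in $s>0$, and
$$E_n(k;s)=E_\infty(k;s)-\frac{s^2}{6\beta n^2}\,\partial_s^2E_\infty(k;s)+O(n^{-4}).$$
\end{corollary}

Part (c) is the relation of Forrester and Shen, in its form for gap probabilities. The error of order $n^{-2}$ can be placed on rare events, and so the almost sure rate can be much better.

\begin{thm}\label{thm:as}
There is a universal $\delta>0$ with the following property. For every $\beta>0$, all the $f_n$ and $f_\infty$ can be defined on one probability space so that, almost surely, $f_n$ and $f_\infty$ have exactly the same zeros in $(-n^\delta,n^\delta)$ for all large $n$, and
$$\|f_n-f_\infty\|_R=O(n^{-A})\qquad\text{for all }R,A>0 .$$
\end{thm}

This coupling is different from that of virtual isometries, and we make no claim about the pathwise rate in the latter.

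The proof compares dimension $n$ with dimensions $n-1$ and $n+1$, using the interlacing kernels of \cite{Ne,AN}. The key observation is that the moments of these two steps are exchanged by $n\mapsto-n$. Section \ref{sec:est} contains a priori estimates. In Section \ref{sec:step} we prove this symmetry and deduce an even expansion for smooth functionals. In Section \ref{sec:local} we remove the smoothness assumption by resampling the zeros near the origin. Theorems \ref{thm:main}(i) and \ref{thm:as} are proved in Section \ref{sec:proof}. In Section \ref{sec:first} we compute the first correction, prove Corollary \ref{cor}, and end with two questions.

\section{Some estimates on the logarithmic derivative of $f_n$}\label{sec:est}

Constants may always depend on $\beta$. We set $\vt=\beta/2$, $\gamma=2/\beta$ and
$$K(u)=\frac1n\cot\frac un,\qquad K_j(z)=K(z-x_j),\qquad Y=1+m^2+(1-\gamma)m' .$$
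Unless another function is specified, $m=f_n'/f_n=\sum_jK_j$. Note that $K'=-K^2-n^{-2}$. For any $f\in\Pc$,
\begin{equation}\label{eq:herg}
\sum_y\frac1{|z-y|^2}=\frac{|\Im m(z)|}{|\Im z|},\qquad m(z)-m(z_0)=\sum_y\frac{z_0-z}{(z-y)(z_0-y)} .
\end{equation}

We begin with the loop equation and a local law. The argument for the latter is that of Bourgade, Mody and Pain \cite{BMP}; see also \cite{BSZ}.

\begin{proposition}
For $z\notin\R$ and any $C^1$ function $H$ on $(\R/\pi n\Z)^n$,
\begin{equation}\label{eq:loop}
\E[H\,Y(z)]=-\gamma\,\E\sum_jK_j(z)\,\partial_{x_j}H .
\end{equation}
For $1\le n\le\infty$, $q\ge1$ and $0<|\Im z|\le n$,
\begin{equation}\label{eq:LL}
\|m(z)+i\operatorname{sgn}\Im z\|_{L^q}\le C\sqrt q\,/|\Im z| .
\end{equation}
\end{proposition}

\begin{proof}
Integration by parts gives
$$\E\Big[\sum_j\partial_{x_j}(HK_j)+\beta H\sum_{j\ne k}K_jK(x_j-x_k)\Big]=0.$$
Since $(K_j-K_k)K(x_j-x_k)=K_jK_k+n^{-2}$, the double sum equals $(1+m^2+m')/2$. This proves \eqref{eq:loop}.

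Let $\eta=\Im z\in(0,n]$, let $q$ be an integer and $P=1+m(z)^2$. We have $|K_j|\le2/\eta$ and $\sum_j|K_j'|\le|m|/\eta$. Taking $H=P^{q-1}\bar P^q$ gives
$$\E|P|^{2q}\le C\eta^{-1}\E\big[|m||P|^{2q-1}\big]+Cq\eta^{-2}\E\big[|m|^2|P|^{2q-2}\big].$$
Put $a=\|P\|_{L^{2q}}$ and $t=\sqrt q/\eta$. As $|m|^2\le1+|P|$, H\"older's inequality yields $a^2\le Ct^2(1+a)$, so $a\le C(t+t^2)$. Since $\Im m\le0$, we have $|m+i|\le\min(|P|,|P|^{1/2})$, and \eqref{eq:LL} follows. The lower half-plane is obtained by conjugation, and $n=\infty$ by Fatou's lemma.
\end{proof}

We will also use the Helffer--Sj\"ostrand formula. Let $\phi\in C^\infty(\R)$ be real and equal, outside a compact set, to $\phi_0(y)=\sum_{l=1}^dt_ly^{-l}$. Choose a smooth extension $\tilde\phi$ to $\C$, equal to $\phi_0$ outside a compact set, with $\bar\partial\tilde\phi=O(|\Im z|^A)$ for all $A$. For $f\in\Pc$, Stokes' formula for $\tilde\phi m$ on a large disc gives
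\begin{equation}\label{eq:HS}
-\frac1\pi\int_\C\bar\partial\tilde\phi\;m=\sum_y(\phi-\phi_0)(y)-\sum_{l=1}^dt_l\frac{m^{(l-1)}(0)}{(l-1)!}.
\end{equation}

Next comes the Gibbs property, which for the $\mathrm{Sine}_\beta$ process is due to \cite{DHLM}. Let $S_\eps(u)=\sin(\sqrt\eps\,u)/\sqrt\eps$ and $K^\eps=S_\eps'/S_\eps$. Thus $K^\eps=K$ for $\eps=n^{-2}$, and $K^0(u)=1/u$.

\begin{lemma}\label{lem:gibbs}
Let $1\le n\le\infty$, $\eps=n^{-2}$ and $0<b<\pi n/2$. Let $N$ be the number of zeros of $f_n$ in $(-b,b)$, and $g=m-\sum_{|y|<b}K^\eps(\cdot-y)$. Given $(N,g)$, these zeros, in random order, have a density on $(-b,b)^N$ proportional to
\begin{equation}\label{eq:rho}
\rho(u)=\prod_{k<l}|S_\eps(u_k-u_l)|^\beta\prod_k\exp\Big(\beta\int_0^{u_k}g\Big).
\end{equation}
\end{lemma}

\begin{proof}
For finite $n$ this is read from the joint density. Equivalently, the law of $f_n$ is invariant when these zeros are resampled from \eqref{eq:rho}, with $N$ and $g$ fixed. The resampling kernel is weakly continuous in $(\eps,f)$ at every $f\in\Pc$ with $f(\pm b)\ne0$. This condition holds almost surely for $f_\infty$, so the invariance passes to the limit.
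\end{proof}

For $f\in\Pc$ and fixed $d$, define $f^{[L]}(z)=e^{P(z)}\prod_{|y|<L}(1-z/y)$, where $P$ is the Taylor polynomial of degree $d$ at $0$ of $\log\big(f(z)/\prod_{|y|<L}(1-z/y)\big)$. This is a function of $\Pi_{L,d}f$.

\begin{proposition}\label{prop:approx}
There is $\mu>0$, depending only on $\beta$, such that for $1\le n\le\infty$ and $L\ge1$,
$$\E\min\big(1,\|f_n-f_n^{[L]}\|_R\big)\le C_{d,R}\,L^{-\mu d}.$$
\end{proposition}

\begin{proof}
We first show that, for some $\mu_0=\mu_0(\beta)\in(0,1]$,
\begin{equation}\label{eq:tail}
\P(\|f_n\|_R>t)\le C_Rt^{-\mu_0}.
\end{equation}
By \eqref{eq:LL}, the event $|m(i)|\le T$, where $T\ge1$, has probability at least $1-Ce^{-cT^2}$. On this event, \eqref{eq:herg} and the product $f_n(z)=e^{z\Re m(i)}\prod_y(1-z/y)e^{zy/(1+y^2)}$ give
$$\|f_n\|_R\le e^{C_RT}\prod_{|y|<1}|y|^{-1}.$$
Use Lemma \ref{lem:gibbs} with $b=1$. By \eqref{eq:herg}, our event is contained in the $(N,g)$-measurable event $\Omega$ on which $N\le2T$ and $|g|\le CT$ on $[-\frac12,\frac12]$. Since $g$ is nonincreasing on $(-1,1)$, we have $\rho\le e^{CT^2}$ on $\Omega$. Jensen's inequality on $[-\frac12,\frac12]^N$ gives $\int\rho\ge e^{-CT^2}$. Hence $\E[\prod_{|y|<1}|y|^{-1/2};\Omega]\le e^{CT^2}$, and
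$$\P(\|f_n\|_R>t)\le Ce^{-cT^2}+e^{C_RT+CT^2}t^{-1/2}.$$
Taking for $T^2$ a small multiple of $\log t$ proves \eqref{eq:tail}.

We may assume $L\ge2R$. For $|z|\le R$,
$$\Big|\log\frac{f_n(z)}{f_n^{[L]}(z)}\Big|=\Big|\sum_{l>d}\frac{z^l}l\sum_{|y|\ge L}y^{-l}\Big|\le X:=C_{d,R}\sum_{|y|\ge L}|y|^{-d-1},$$
and $\E X=O(L^{-d})$. Outside an event of probability $O(L^{-\mu_0d/4})$ we have $X\le L^{-d/2}$ and $\|f_n\|_R\le L^{d/4}$. The result follows with $\mu=\mu_0/4$.
\end{proof}

\section{Precise estimates for a change of dimension}\label{sec:step}

Let $n\ge2$ and $\nu\in\{n,-n\}$, so that $|\nu-1|$ is $n-1$ or $n+1$. Take $(s_0,\dots,s_n)$ independent of $f_n$, as follows. If $\nu=n$, then $s_0=0$ and $(s_1,\dots,s_n)$ is Dirichlet with all parameters $\vt$. If $\nu=-n$, the vector has a density on $\R\times(0,\infty)^n$ proportional to
\begin{equation}\label{eq:fwd}
\big(s_0^2+(1+s_1+\dots+s_n)^2\big)^{-\vt n-1}\prod_{j=1}^ns_j^{\vt-1}.
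\end{equation}
Put $M=s_0+\sum_{j=1}^nns_jK_j$. The next lemma rewrites the consistency of the Cauchy $\beta$-ensembles under the Dixon--Anderson kernel \cite{Ne,AN}.

\begin{lemma}
With $h=z/(\nu-1)$, the function
$$\tilde f(z)=f_n(z+h)\,\big[\cos h-M(z+h)\sin h\big]$$
has the law of $f_{|\nu-1|}$.
\end{lemma}

\begin{proof}
Write $D$ for the modulus of the Vandermonde determinant, and $P_w$ for the monic polynomial with roots $w$. The points $w_j=\cot(x_j/n)$ have a density $p_n(w)$ proportional to $D(w)^\beta\prod_j(1+w_j^2)^{-\vt(n-1)-1}$, and $f_n(nt)=(\sin t)^nP_w(\cot t)$.

On interlacing pairs $v\in\R^{n+1}$, $w\in\R^n$, consider the density proportional to
$$D(v)D(w)\,\mathcal R^{\vt-1}\prod_l(1+v_l^2)^{-\vt n-1},\qquad \mathcal R=\prod_{l,j}|v_l-w_j|,$$
and write
$$\frac{P_w(X)}{P_v(X)}=\sum_l\frac{s'_l}{X-v_l},\qquad \frac{P_v(X)}{P_w(X)}=X+s_0+\sum_js_j\frac{1+Xw_j}{w_j-X}.$$
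We make the two classical changes of variables, whose Jacobians are Cauchy determinants (see \cite[Chapter 4]{Fo}).

For fixed $v$, the vector $s'$ ranges over the simplex, $\prod s_l'=\mathcal R/D(v)^2$, and $ds'=D(w)D(v)^{-1}dw$. So $v$ has density $p_{n+1}$, and $s'$ is an independent Dirichlet vector.

For fixed $w$, put $r_j=s_j(1+w_j^2)$. Then $(s_0,r)$ ranges over $\R\times(0,\infty)^n$, $\prod r_j=\mathcal R/D(w)^2$, and $ds_0\,dr=D(v)D(w)^{-1}dv$. Moreover $P_v(i)/P_w(i)=s_0+i(1+\sum_{j\ge1}s_j)$. So $w$ has density $p_n$, and $s$ is independent of $w$ with density \eqref{eq:fwd}.

It remains to set $X=\cot t$. If $w=\cot\varphi$, then
$$\frac{1+Xw}{w-X}=\cot(t-\varphi),\qquad\frac1{(X-w)\sin t}=\cos t-\sin t\,\cot(t-\varphi).$$
The case $\nu=-n$ follows from the formula for $P_v/P_w$ with $t=-h$. The case $\nu=n$ follows from the formula for $P_w/P_v$, one dimension lower, with $t=h$.
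\end{proof}

Here is the symmetry between the two steps. Since $K$ is even in $n$, the formula below involves the dimension and the direction of the step only through $\nu$.

\begin{proposition}\label{prop:dual}
For $k\le\vt n$,
\begin{equation}\label{eq:mom}
\prod_{j=0}^{k-1}\Big(\vt+\frac j\nu\Big)\;\E\big[M(z_1)\cdots M(z_k)\,\big|\,f_n\big]=\sum_{\sigma\in\mathfrak S_k}\ \prod_{I\text{ cycle of }\sigma}\vt\,\Sigma\big((z_a)_{a\in I}\big),
\end{equation}
where, with the value at coinciding points defined by continuity,
\begin{equation}\label{eq:Sigma}
\Sigma(z_1,\dots,z_l)=\nu^{1-l}\cos\frac{l\pi}2+\sum_{a=1}^lm(z_a)\prod_{a'\ne a}K(z_{a'}-z_a).
\end{equation}
\end{proposition}

\begin{proof}
Let $A=\vt n$ and $X=s_0t+\sum_js_jc_j$. For $\nu=n$, the moments of the Dirichlet law give
\begin{equation}\label{eq:gen1}
A(A+1)\cdots(A+k-1)\frac{\E X^k}{k!}=[u^k]\prod_j(1-uc_j)^{-\vt}.
\end{equation}
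For $\nu=-n$, put $s=s_1+\dots+s_n$. Then $(s_j/s)_{j\ge1}$, $s$ and $s_0/(1+s)$ are independent. The first is Dirichlet, and the others have densities proportional to $s^{A-1}(1+s)^{-2A-1}$ and $(1+x^2)^{-A-1}$. Two beta integrals give
$$\E[s^ps_0^{2l}]=\frac{A(A+1)\cdots(A+p-1)}{A(A-1)\cdots(A-p-2l+1)}\,(2l)!\binom Al,$$
and odd powers of $s_0$ give zero. Together with \eqref{eq:gen1}, this yields
\begin{equation}\label{eq:gen2}
A(A-1)\cdots(A-k+1)\frac{\E X^k}{k!}=[u^k]\,(1+u^2t^2)^A\prod_j(1-uc_j)^{-\vt}.
\end{equation}
Both generating functions equal $\exp(\vt\sum_{l\ge1}e_lu^l/l)$, where
$$e_l=\sum_jc_j^l-2nt^l\cos(l\pi/2)\mathbf 1_{\nu<0}.$$
Take $c_j=\sum_a\alpha_aK_j(z_a)$ and $t=\sum_a\alpha_a/n$, so that $nX=\sum_a\alpha_aM(z_a)$. Extracting the coefficient of $\alpha_1\cdots\alpha_k$ gives \eqref{eq:mom} with
\begin{equation}\label{eq:Sigma2}
\Sigma(z_1,\dots,z_l)=\sum_j\prod_aK_j(z_a)-2n^{1-l}\cos(l\pi/2)\mathbf 1_{\nu<0}.
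\end{equation}
Finally, Hermite's cotangent identity reads
$$\prod_aK(z_a-x)=n^{-l}\cos\frac{l\pi}2+\sum_aK(z_a-x)\prod_{a'\ne a}K(z_{a'}-z_a);$$
it is checked by comparing the poles in $x$ and the sum of the limits at $\pm i\infty$. Summing it over $x=x_j$ turns \eqref{eq:Sigma2} into \eqref{eq:Sigma}, because $\cos(l\pi/2)=0$ for odd $l$.
\end{proof}

From \eqref{eq:gen1}--\eqref{eq:Sigma2} and $|K_j|^2\le|K_j'|+n^{-2}$ we get, for every integer $q\ge1$ and $n\ge n_0(q)$,
\begin{equation}\label{eq:Mmom}
\E(ns_j)^q\le C_q\quad(j\ge1),\qquad \E\big[|M(z)|^{2q}\,\big|\,f_n\big]\le C_q\Big(1+|m(z)|^2+\sum_y|z-y|^{-2}\Big)^q .
\end{equation}

Now treat $h$ as a free variable, and expand
\begin{equation}\label{eq:Delta}
\int_0^hm(z+t)\,dt+\log\big(\cos h-M(z+h)\sin h\big)=\sum_{l\ge1}h^l\Delta_l(z).
\end{equation}
The $\Delta_l$ are universal polynomials in $m$, $M$ and their derivatives. The first three are
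\begin{equation}\label{eq:D123}
\begin{gathered}
\Delta_1=m-M,\qquad\Delta_2=\tfrac12m'-M'-\tfrac12(1+M^2),\\
\Delta_3=\tfrac16m''-\tfrac12M''-MM'-\tfrac13M(1+M^2).
\end{gathered}
\end{equation}
Let $\tilde m=\tilde f'/\tilde f$, and let $\Dc$ be the set of $z$ with $|z|\le n^{1/10}$ at distance at least $n^{-1/10}$ from the zeros of $f_n$.

\begin{lemma}\label{lem:exp}
There is an event $\Ec$, of probability $1-O(n^{-A})$ for every $A$, on which, for every $k\ge0$ and uniformly on $\Dc$,
$$\tilde m-m=\sum_{l=1}^k(\nu-1)^{-l}(z^l\Delta_l)'+O_k(n^{-(k+1)/2}).$$
\end{lemma}

\begin{proof}
Let $\Ec$ be the event that $ns_j\le n^{1/30}$ for all $j\ge1$, and that $|m|+|M|\le n^{1/30}$ at all non-real Gaussian integers of modulus at most $n$. Its probability is controlled by \eqref{eq:LL} and \eqref{eq:Mmom}. Compare $z$ with the nearest such integer, using \eqref{eq:herg} and its analogue for $M$, which has weights $ns_j$. For large $n$ this gives $|m|+|M|\le n^{1/5}$ within distance $\frac12n^{-1/10}$ of $\Dc$. So the left side of \eqref{eq:Delta} is holomorphic and bounded for $|h|\le cn^{-1/5}$ and $z$ within $\frac14n^{-1/10}$ of $\Dc$. At $h=z/(\nu-1)=O(n^{-9/10})$ it equals $\log(\tilde f/f_n)$. By Cauchy's estimates, the remainder after $k$ terms has $z$-derivative $O(n^{1/10-7(k+1)/10})$.
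\end{proof}

We now introduce a class of smooth functionals at a scale $b\ge b_0$, where $b_0$ is a large universal constant. In this section and the next, $X\lesssim X'$ means $|X|\le Cb^\kappa X'$. The integer $\kappa$ may change from line to line, but \emph{it depends only on the order of the expansion or derivative considered}. The constant $C$ may also depend on $\beta$, on $d$, and on the index $p$ below. Put
$$Q_b(m)=m(b)^2-m'(b)-m'(-b),\qquad B=b^{17},\qquad r=b^{-9}.$$
On $\Pc$, the function $Q_b$ is continuous with values in $[0,\infty]$. If $Q_b\le4B$, the zeros are at distance at least $2r$ from $\pm b$, and
\begin{equation}\label{eq:ann}
|m(z)|+\sum_y|z-y|^{-2}\lesssim1\qquad\text{on }\Ac=\{z:||z|-b|<r\}.
\end{equation}
Let $\Kc$ be the convex hull of $\{f'/f:f\in\Pc,\ Q_b\le4B\}$. For $p\ge1$, let $\Hc_p$ be the real Banach space of bounded holomorphic functions on $\{||z|-b|<r(1-2^{-p})\}$ which are real on $\R$.

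A \emph{test functional} is a smooth function $\Phi$ on a neighbourhood of $\Kc$ in some $\Hc_p$, which vanishes where $Q_b>2B$, and such that
$$|\Phi|_l(m):=\max_{j\le l}\|D^j\Phi(m)\|\qquad\text{satisfies}\qquad[\Phi]_l:=\sup_{\Kc}|\Phi|_l<\infty\quad\text{for all }l.$$
For $f\in\Pc$ we set $\Phi(f)=\Phi(f'/f)$ if $Q_b\le4B$, and $\Phi(f)=0$ otherwise; likewise for $|\Phi|_l(f)$. Then $\Phi$ is bounded and continuous on $\Pc$.

\begin{proposition}\label{prop:smooth}
There are linear forms $\ell_j$ on test functionals, with $\ell_0(\Phi)=\E\Phi(f_\infty)$ and $\ell_j(\Phi)\lesssim\E|\Phi|_\kappa(f_\infty)$, such that for all $k,n\ge1$,
\begin{equation}\label{eq:smooth}
\E\Phi(f_n)-\sum_{j<k}\ell_j(\Phi)n^{-j}\lesssim n^{-k}[\Phi]_\kappa .
\end{equation}
Moreover, $\ell_j=0$ for odd $j$.
\end{proposition}

\begin{proof}
\emph{One step.} We construct linear operators $T_j$, independent of $\nu$, which map test functionals on $\Hc_p$ to test functionals on $\Hc_{p+1}$, satisfy $|T_j\Phi|_l\lesssim|\Phi|_{l+j}$ on $\Kc$, and are such that
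\begin{equation}\label{eq:onestep}
\E\Phi(f_{|\nu-1|})-\E\Phi(f_n)-\sum_{j=2}^k\nu^{-j}\,\E\,T_j\Phi(f_n)\lesssim n^{-k-1}[\Phi]_\kappa .
\end{equation}
We may assume that $n$ exceeds any fixed $Cb^{\kappa_0}$, since otherwise \eqref{eq:onestep} is trivial after increasing $\kappa$.

Work on $\Ec$, and suppose first that $Q_b(\tilde m)\le2B$. If $f_n$ had a zero $y$ within $r/2$ of $\pm b$, then at $y+in^{-1/10}\in\Dc\cap\Ac$ we would have $|m|\ge n^{1/10}$ and $\tilde m\lesssim1$. This contradicts Lemma \ref{lem:exp}. So that lemma applies on the discs of radius $r/4$ around $\pm b$, and gives $Q_b(m)\le3B$. Therefore $\Phi(\tilde f)=\Phi(f_n)=0$ when $Q_b(m)>3B$.

When $Q_b(m)\le3B$, we have $\Ac\subset\Dc$ and $\tilde m-m=O(n^{-1/2})$ on $\Ac$. Thus $Q_b(\tilde m)\le4B$, and the segment $[m,\tilde m]$ lies in $\Kc$. With $U=\sum_{l=1}^{2k+1}(\nu-1)^{-l}(z^l\Delta_l)'$, Taylor's formula gives
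$$\Phi(\tilde m)-\Phi(m)-\sum_{l=1}^{2k+1}\frac1{l!}D^l\Phi(m)[U,\dots,U]\lesssim n^{-k-1}[\Phi]_{2k+2}.$$
By \eqref{eq:Mmom}, \eqref{eq:ann} and Cauchy's formula, the sum has $L^2$ norm $\lesssim[\Phi]_{2k+1}$ on $\{Q_b(m)\le3B\}$. Hence the complement of $\Ec$ contributes negligibly to all the expectations.

By Cauchy's formula, the complexified form $D^l\Phi(m)$ acts on functions of $l$ variables which are holomorphic in a slightly larger annulus. The conditional expectation of the $l$-th term is obtained by applying this form to $\E[U(z_1)\cdots U(z_l)\mid f_n]/l!$. That function is computed from \eqref{eq:mom}, by differentiating and restricting to diagonals.

Put $x=1/\nu$. Then $K(u)=x\cot(xu)$, and the sum in \eqref{eq:Sigma} equals
$$-\frac1{2\pi i}\oint m(w)\prod_aK(z_a-w)\,dw,$$
the integral being over the boundary of an annulus containing the $z_a$. So $\E[U(z_1)\cdots U(z_l)\mid f_n]$ is given by one expression for both signs of $\nu$. This expression is a continuous polynomial in $m\in\Hc_{p+1}$, is holomorphic in $|x|\le c/b$, and is divisible by $x^l$. On an annulus intermediate between those of $\Hc_p$ and $\Hc_{p+1}$, it is $\lesssim(1+\|m\|)^\kappa$. We define $T_j\Phi(m)$ as the coefficient of $x^j$ in the resulting sum over $l$, for any $k\ge j$. It involves only $D\Phi,\dots,D^j\Phi$ and has the stated properties. The coefficient of $x$ vanishes because $\E[M\mid f_n]=m$. This proves \eqref{eq:onestep}.

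\emph{The expansion.} Sum \eqref{eq:onestep} over positive $\nu>n$ and use $\E\Phi(f_\nu)\to\E\Phi(f_\infty)$:
$$\E\Phi(f_n)-\E\Phi(f_\infty)-\sum_{j=2}^k\sum_{\nu>n}\nu^{-j}\,\E\,T_j\Phi(f_\nu)\lesssim n^{-k}[\Phi]_\kappa .$$
For $k=1$ this is \eqref{eq:smooth}. For $k\ge2$, insert \eqref{eq:smooth} for $T_j\Phi$ at order $k+1-j$, and expand the sums $\sum_{\nu>n}\nu^{-l}$ by the Euler--Maclaurin formula. This proves \eqref{eq:smooth} by induction. Each $\ell_j(\Phi)$ is a finite linear combination of terms $\E\,T_{j_1}\cdots T_{j_q}\Phi(f_\infty)$, which gives the bound on $\ell_j$.

\emph{Parity.} Inserting \eqref{eq:smooth} in \eqref{eq:onestep} with $\nu=n$ gives the identity of formal series
$$\sum_{j\ge0}\big((\nu-1)^{-j}-\nu^{-j}\big)\ell_j=\sum_{j\ge0}\sum_{l\ge2}\nu^{-j-l}\,\ell_j\circ T_l .$$
For $j\ge1$, the coefficient of $\nu^{-j-1}$ expresses $j\ell_j$ in terms of $\ell_0,\dots,\ell_{j-1}$. Now take $\nu=-n$, so that $n^{-j}=(-1)^j\nu^{-j}$ and $(n+1)^{-j}=(-1)^j(\nu-1)^{-j}$. We obtain the same identity for the sequence $(-1)^j\ell_j$. The two sequences have the same first term, so they coincide.
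\end{proof}

\section{From smooth functionals to local functionals}\label{sec:local}

The aim of this section is the following result. It is essential that $\kappa$ does not depend on $d$.

\begin{proposition}\label{prop:local}
Let $G$ be local of type $(L,d)$. There are numbers $a_j(G)$, with $a_0(G)=\E G(f_\infty)$, such that for all $k,n\ge1$,
\begin{equation}\label{eq:local}
\Big|\E G(f_n)-\sum_{j<k}\frac{a_j(G)}{n^{2j}}\Big|\le\frac{CL^\kappa}{n^{2k}}\|G\|_\infty,\qquad\max_{j<k}|a_j(G)|\le CL^\kappa\|G(f_\infty)\|_{L^2},
\end{equation}
where $\kappa=\kappa(k)$ and $C=C(\beta,k,d)$.
\end{proposition}

We may assume $L\ge b_0$. We first select, in a smooth way, a window $(-b,b)$ with no zero near its endpoints and with well spread zeros in $(b/2,b)$.

Fix a smooth $\omega:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\omega(\infty)=0$. By linear independence, there are $\varphi_1,\dots,\varphi_d\in C_c^\infty(\frac12,1)$ with $-l\int\varphi_j(t)t^{-l-1}dt=\pi\delta_{lj}$ for $1\le l,j\le d$. For $a,b\ge2L$, using the Hilbert--Schmidt norm on $d\times d$ matrices, set
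$$\Gamma_a(l,j)=-\frac la\sum_y\varphi_j(y/a)(y/a)^{-l-1},\qquad\chi_a=\omega(Q_a/a)\,\omega\big(32\|\Gamma_a-\mathrm{Id}\|^2\big),$$
$$V_b=\exp\Big(-\int_{2L}^b\chi_a\,da\Big).$$
Then
\begin{equation}\label{eq:partition}
1=V_{b'}+\int_{2L}^{b'}\chi_bV_b\,db\qquad(b'\ge2L).
\end{equation}

\begin{lemma}\label{lem:V}
For $4L\le b\le n\le\infty$ and every $A$, we have $\E V_b(f_n)\le C_{A,d}\,b^{-A}$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:HS}, applied to $f_n(a\,\cdot)$ with $\tilde\phi$ supported in $|\Im z|\le1$, and \eqref{eq:LL} give $\Gamma_a-\mathrm{Id}=O(1/a)$ in every $L^q$. So, with probability $1-O(b^{-A})$, we have $\int_{b/2}^b\|\Gamma_a-\mathrm{Id}\|\,da\le\sqrt b$, and also $|m(j+i)|\le b^{1/10}$ for all integers $|j|\le b+1$.

On this event, \eqref{eq:herg} shows that $[-b-1,b+1]$ contains $O(b^{11/10})$ zeros. Hence, for $a\in[b/2,b]$ outside a set of measure $O(b^{9/10})$, the points $\pm a$ are at distance at least $b^{-1/5}$ from the zeros, and $32\|\Gamma_a-\mathrm{Id}\|^2\le1$. For these $a$, comparison with the nearest $j+i$ gives $m(a)=O(b^{3/10})$ and $m'(\pm a)=O(b^{1/2})$. If $b$ is large, it follows that $\chi_a=1$, and so $V_b\le e^{-b/4}$.
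\end{proof}

The next lemma replaces the merely measurable function $G\chi_bV_b$ by a test functional with the same expectation.

\begin{lemma}\label{lem:smoothing}
Let $b\ge2L$. There are $\eps_0>0$ with $1/\eps_0\lesssim1$, and test functionals $\Phi_\eps$ on $\Hc_1$, jointly smooth in $(\eps,m)$ near $[0,\eps_0]\times\Kc$, with the following properties.

\textup{(a)} If $n\le\infty$ and $\eps=n^{-2}\le\eps_0$, then $\E\Phi_\eps(f_n)=\E(G\chi_bV_b)(f_n)$.

\textup{(b)} On $[0,\eps_0]\times\Kc$, the derivatives of $\Phi_\eps(m)$ in $(\eps,m)$ of each order $\ge0$ are $\lesssim\Theta(\eps,m)$, where $\Theta\le\|G\|_\infty$ and $\E[\Theta(0,f_\infty'/f_\infty);Q_b\le4B]\le\E(|G|V_b)(f_\infty)$.
\end{lemma}

\begin{proof}
\emph{Construction.} For $m\in\Hc_1$, let $m_+$ be the part of its Laurent series with nonnegative powers. The function $k_\eps(u)=K^\eps(u)-1/u$ is holomorphic in $(\eps,u)$ for $|\eps u^2|\le1$, and is $O(|\eps u|)$ there. Put
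$$g=m_+-\frac1{2\pi i}\oint_{|w|=b}k_\eps(\cdot-w)m(w)\,dw,\qquad N(m)=\frac1{2\pi i}\oint_{|w|=b}m(w)\,dw.$$
When $m=f_n'/f_n\in\Kc$ and $\eps=n^{-2}$, these are the $g$ and $N$ of Lemma \ref{lem:gibbs}. For an integer $1\le N\le8b^3$ and $u\in[-b,b]^N$, let
$$m_u=g+\sum_{k=1}^NK^\eps(\cdot-u_k).$$
The quantities $G$, $\chi_a$ for $a\le b$, $V_b$ and $\psi:=\omega(Q_b/B)$ depend only on the logarithmic derivative near $[-b,b]$, so they can be evaluated at $m_u$. With $\rho$ as in \eqref{eq:rho}, define the following integrals over $(-b,b)^N$:
$$\mathcal Z_N=\int\rho\,du,\qquad I_N=\int\psi\rho\,du,\qquad J_N=\int G\chi_bV_b\,\rho\,du .$$
Since $\chi_b\le\psi$, we have $J_N=0$ whenever $I_N=0$; we then read $J_N/I_N$ as $0$. Set
$$\Phi_\eps(m)=\psi(m)\sum_{1\le N\le8b^3}\omega\big(16(N(m)-N)^2\big)\frac{J_N}{I_N}.$$
Near a given $m$, only an integer $N$ with $|N(m)-N|<\frac12$ can contribute. We put $\Theta=\mathcal Z_N^{-1}\int|G|V_b\,\rho\,du$ for that $N$, and $\Theta=0$ if there is none in the sum.

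On $\Pc$, the condition $\chi_b\ne0$ forces $1\le N\le8b^3$, because then $\Gamma_b\ne0$ and $N/(2b)^2\le Q_b\le2b$. By Lemma \ref{lem:gibbs},
$$\Phi_\eps(f_n)=\psi\,\frac{\E[G\chi_bV_b\mid N,g]}{\E[\psi\mid N,g]}.$$
This gives (a), and the same lemma gives the claim on the expectation of $\Theta$. It remains to bound the derivatives, for a fixed $N$.

For $m\in\Kc$, all the terms involving $k_\eps$ are $\lesssim\eps$. We choose $\eps_0$ so that their total contribution to each of $g$, $m_u$ and $m_u'$ is at most $1$ on $[-b,b]$. We will decrease $\eps_0$ once more below. On the support of $\omega(Q_a(m_u)/a)$ we have $\sum_k(a\pm u_k)^{-2}\lesssim1$, and similarly for $\psi(m_u)$. So $\chi_a(m_u)$ and $\psi(m_u)$ are smooth in $(u,\eps,m)$ with derivatives $\lesssim1$, and the derivatives of $\chi_bV_b$ are $\lesssim V_b$. The derivatives of positive order of $\log\rho$ in $(\eps,m)$ are smooth in $u$ and $\lesssim1$. Hence all derivatives of $I_N$ are $\lesssim\mathcal Z_N$.

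\emph{The denominator.} If $Q_b(m_u)>2b$ for all $u\in[-b,b]^N$, then by compactness $J_N$ vanishes near $(\eps,m)$ and there is nothing to prove. Otherwise, for some $u$,
$$|m_u(b)|\le\sqrt{2b},\qquad-m_+'(b)-m_+'(-b)+\sum_k(b-u_k)^{-2}\le3b .$$
Since $m\in\Kc$, the function $-m_+'$ is a positive combination of terms $(z-y)^{-2}$ with $|y|>b$. It is thus nonnegative and convex on $[-b,b]$. It follows that $|m_+'|\le3b$ and $|m_+|,|g|\le C_0b^2$ on $[-b,b]$, with $C_0$ universal.

Let $\sigma=1-b^{-6}$. For every $u\in[-\sigma b,\sigma b]^N$ we get $Q_b(m_u)=O(b^{16})\le B$, so $\psi(m_u)=1$. By concavity of the sine, $|S_\eps(\sigma v)|\ge\sigma|S_\eps(v)|$ for $|v|\le2b$. The change of variables $u\mapsto\sigma u$ therefore gives
\begin{equation}\label{eq:I}
I_N\ge\sigma^{N+\beta N^2/2}\,e^{-\beta C_0Nb^{-3}}\mathcal Z_N\ge c\,\mathcal Z_N .
\end{equation}

\emph{The numerator.} We integrate by parts, as in Malliavin calculus, so that no derivative falls on $G$. The value $G(m_u)$ is a function of the points of $u$ in $(-L,L)$ and of the vector
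$$p_l=-\frac{b^l\,m_u^{(l-1)}(0)}{(l-1)!}=\sum_k(b/u_k)^l+p_l^{\rm reg},\qquad1\le l\le d .$$
By Cauchy's formula on $|z|=b$, the term $p^{\rm reg}$ is smooth in $(u,\eps,m)$. Its derivatives are $\lesssim1$ and its gradient in $u$ is $\lesssim\eps$. Thanks to the normalisation by $b^l$, the exponents do not depend on $d$.

The vector fields $X_j=\sum_k\varphi_j(u_k/b)\partial_{u_k}$ move only points of $(b/2,b)$, an interval disjoint from $(-L,L)$. They satisfy $X_jp_l-\Gamma_b(l,j)\lesssim\eps$. On the support of $\chi_b$ we have $\|\Gamma_b-\mathrm{Id}\|\le\frac14$. After decreasing $\eps_0$, the matrix $(X_jp_l)$ has there an inverse of operator norm at most $2$. Moreover,
$$X_j\log\rho=\beta\sum_{k<l}\big(\varphi_j(u_k/b)-\varphi_j(u_l/b)\big)K^\eps(u_k-u_l)+\beta\sum_k\varphi_j(u_k/b)g(u_k)$$
is smooth across the diagonals, with derivatives $\lesssim1$.

Let $\partial$ be the derivative in a unit direction of $(\eps,m)$. Near the support of $\chi_b$, let $X$ be the linear combination of the $X_j$ such that $Xp=\partial p$. As $\partial p=\partial p^{\rm reg}$, its coefficients are smooth with derivatives $\lesssim1$. Let $H(u,\eps,m)$ be smooth and supported in the support of $\chi_b$. If $G$ is $C^1$ in $p$ with bounded gradient, then $\partial G=XG$, and integration by parts gives
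$$\partial\int GH\rho\,du=\int GH_1\rho\,du,\qquad H_1=\partial H+H\,\partial\log\rho-\operatorname{div}(HX)-H\,X\log\rho .$$
Integrated along a segment, this identity extends to all bounded Borel $G$ by the monotone class theorem. The function $H_1$ is smooth, linear in the direction, and supported in the support of $\chi_b$. If all the derivatives of $H$ are $\lesssim V_b$, so are those of $H_1$. Starting from $H=\chi_bV_b$ and iterating, we find that $J_N$ is smooth, with derivatives $\lesssim\mathcal Z_N\Theta$. Together with \eqref{eq:I}, this proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Expand $\Phi_\eps$ by Taylor's formula at $\eps=0$, put $\eps=n^{-2}$, and apply Proposition \ref{prop:smooth} to each coefficient. Only even powers of $n$ appear, and we get
$$\E(G\chi_bV_b)(f_n)=\sum_{j\le k}c_j(b)n^{-2j}+O\big(b^\kappa n^{-2k-2}\|G\|_\infty\big).$$
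(For $n^{-2}>\eps_0$ this is trivial after increasing $\kappa$.) Here $c_0(b)=\E(G\chi_bV_b)(f_\infty)$, and by the Cauchy--Schwarz inequality
$$|c_j(b)|\le Cb^\kappa\|G(f_\infty)\|_{L^2}\|V_b(f_\infty)\|_{L^2}.$$
Set $a_j(G)=\int_{2L}^\infty c_j(b)\,db$. Lemma \ref{lem:V} and $V_b\le1$ give the second bound in \eqref{eq:local}, and \eqref{eq:partition} gives $a_0(G)=\E G(f_\infty)$.

Let $b'=n^{1/(\kappa+1)}$. If $b'\ge4L$, integrate the expansion over $[2L,b']$ and use \eqref{eq:partition}. By Lemma \ref{lem:V}, the term $V_{b'}$ and the integrals $\int_{b'}^\infty c_j$ contribute $O(n^{-A}\|G\|_\infty)$ for all $A$. This gives the first bound in \eqref{eq:local}. If $b'<4L$, that bound is trivial after increasing $\kappa$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}(i) and \ref{thm:as}}\label{sec:proof}

Asymptotic expansions are unique, so the $a_j$ are linear and do not depend on any choice made in their construction.

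\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The local case is Proposition \ref{prop:local}. Let $F$ take values in $[0,1]$ and be $1$-Lipschitz for $\|\cdot\|_R$. Fix $k$, and let $\kappa\ge1$ be the exponent in \eqref{eq:local} at order $k+1$. Since $\kappa$ and $\mu$ do not depend on $d$, we can choose $d$ with $\mu d/2\ge\kappa(k+1)$.

The functional $F_L(f)=F(f^{[L]})$ is local of type $(L,d)$. By Proposition \ref{prop:approx},
$$\|F(f_n)-F_L(f_n)\|_{L^2}\le CL^{-\kappa(k+1)}\qquad(1\le n\le\infty).$$
For $j\le k$ and $L\le L'\le2L$, the second bound in \eqref{eq:local} then gives $|a_j(F_{L'})-a_j(F_L)|\le CL^{-\kappa k}$. So $a_j(F_L)$ has a limit $a_j(F)$, with $a_0(F)=\E F(f_\infty)$ and
\begin{equation}\label{eq:FL}
|a_j(F_L)-a_j(F)|\le CL^{-\kappa k}.
\end{equation}
Now apply the first bound in \eqref{eq:local}, at order $k+1$, to $F_L$ with $L=n^{2/\kappa}$. All the errors are $O(n^{-2k})$, with constants depending only on $\beta$, $k$ and $R$.
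\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:as}]
Let $\kappa$ be the exponent in \eqref{eq:local} for $k=1$, and put $\delta=1/(4\kappa)$ and $L=n^\delta$. For fixed $d$ and large $n$, the laws of $\Pi_{L,d}f_n$ and $\Pi_{L,d}f_\infty$ are within $n^{-3/2}$ in total variation, and
$$\E\min(1,\|f-f^{[L]}\|_d)\le n^{-\mu\delta d/2}\qquad\text{for }f=f_n\text{ and }f=f_\infty .$$
Both statements remain true for $d=d_n$ tending to infinity slowly enough.

For each $n$, extend a maximal coupling of $\Pi_{L,d_n}f_n$ and $\Pi_{L,d_n}f_\infty$ to a coupling of $f_n$ and $f_\infty$. Take the $f_n$ conditionally independent given $f_\infty$. By the Borel--Cantelli lemma, almost surely $\Pi_{L,d_n}f_n=\Pi_{L,d_n}f_\infty$ for large $n$. The zeros in $(-n^\delta,n^\delta)$ then agree, and $f_n^{[L]}=f_\infty^{[L]}$. By Markov's inequality and the Borel--Cantelli lemma again, $\|f_n-f_n^{[L]}\|_{d_n}$ and $\|f_\infty-f_\infty^{[L]}\|_{d_n}$ are almost surely $O(n^{-A})$ for all $A$.
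\end{proof}

\section{Properties of the first correction}\label{sec:first}

We first compute $a_1$ for exponentials of linear statistics. Let $\phi$ be as in \eqref{eq:HS}. For $H$ holomorphic off $\R$, growing at most like a power of $1/|\Im z|$ on bounded sets, put
$$\alpha(H)=-\frac i\pi\int_\C\bar\partial\tilde\phi\;H' .$$
By \eqref{eq:HS}, $F(f)=e^{\alpha(\log f)}$ is a local functional of modulus one. We call it an \emph{exponential}.

\begin{proposition}\label{prop:a1}
If $F$ is an exponential, then $u_F$ is smooth and $a_1(F)=-\frac1{6\beta}\nabla^2u_F(0,1)$.
\end{proposition}

\begin{proof}
Write $\langle X\rangle=\E[F(f_n)X]$. Subscripts on $\alpha$ indicate the variables in which it acts. The forms $\alpha_{zw}$ and $\alpha_{zwv}$ see only the symmetric part of a function, and they vanish on functions which do not depend on one of the variables.

By \eqref{eq:LL} and \eqref{eq:Mmom}, all the functions below have $L^q$ norms bounded by powers of the inverse distances of their arguments to $\R$. Error terms are understood up to such powers. These are harmless because $\bar\partial\tilde\phi$ vanishes to infinite order on $\R$. In particular $u_F$ is smooth. Differentiating $\log f^\tau(z)=cz+\log f(\lambda z)$ gives
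$$\nabla^2u_F(0,1)=\lim_{n\to\infty}\langle\Lambda\rangle,\qquad\Lambda=\alpha(z)^2+\alpha(zm)^2+\alpha(z^2m').$$

We use the step $\nu=n$, for which $\Sigma(z_1,\dots,z_l)=\sum_j\prod_aK_j(z_a)$. We have $\partial_{x_j}F=-F\alpha(K_j)$ and $\sum_jK_jK_j'=-m''/2$. So \eqref{eq:loop}, with $H=F$ and with $H=Fm(z)$, gives
\begin{equation}\label{eq:l1}
\langle Y(z)\rangle=\gamma\langle\alpha_w\Sigma(z,w)\rangle,\qquad\big\langle(mY+\tfrac\gamma2m'')(z)\big\rangle=\gamma\langle m(z)\,\alpha_w\Sigma(z,w)\rangle .
\end{equation}
By rotation invariance, $\E\sum_j\partial_{x_j}H=0$. Taking $H=F$ gives $\langle\alpha(m)\rangle=0$. From this, and from $H=F\alpha(z^2m)$, we get
\begin{equation}\label{eq:l2}
\big\langle\alpha_{zw}\big((z-w)(m(w)-m(z))\big)\big\rangle=0,\qquad\langle\alpha(m)\alpha(z^2m)\rangle=-\langle\alpha(z^2m')\rangle .
\end{equation}

Let $X_l=\alpha(z^l\Delta_l)$. Apply Lemma \ref{lem:exp} with $k=7$. The strip $|\Im z|<n^{-1/10}$ and the complement of $\Ec$ are negligible, so
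\begin{equation}\label{eq:diff}
\E F(f_{n-1})-\E F(f_n)=\frac{\langle X_2+\frac12X_1^2\rangle}{(n-1)^2}+\frac{\langle X_3+X_1X_2+\frac16X_1^3\rangle}{n^3}+O(n^{-4}).
\end{equation}
Below, $\E'$ is the conditional expectation given $f_n$.

\emph{The second order term.} Let $\delta_n=\gamma/(n+\gamma)$. By \eqref{eq:mom} and \eqref{eq:Sigma},
\begin{align*}
\E'M(z)M(w)&=(1-\delta_n)\big(m(z)m(w)+\gamma\Sigma(z,w)\big),\\
\Sigma(z,w)&=K(z-w)(m(w)-m(z))-1/n .
\end{align*}
Hence
\begin{align*}
\E'\Delta_2&=-\tfrac12\big((1-\delta_n)Y+\delta_nm'\big),\\
\E'\Delta_1(z)\Delta_1(w)&=(1-\delta_n)\gamma\Sigma(z,w)-\delta_nm(z)m(w).
\end{align*}
Using \eqref{eq:l1} and symmetrising,
$$\langle X_2+\tfrac12X_1^2\rangle=-\frac{(1-\delta_n)\gamma}4\big\langle\alpha_{zw}\big((z-w)^2\Sigma\big)\big\rangle-\frac{\delta_n}2\big\langle\alpha(zm)^2+\alpha(z^2m')\big\rangle .$$
Now $(z-w)^2K(z-w)=z-w+O(n^{-2})$ and $\alpha_{zw}((z-w)^2)=-2\alpha(z)^2$. By \eqref{eq:l2},
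\begin{equation}\label{eq:second}
\langle X_2+\tfrac12X_1^2\rangle=-\frac\gamma{2n}\langle\Lambda\rangle+O(n^{-2}).
\end{equation}

\emph{The third order term.} Write $\simeq$ for equality up to $O(1/n)$. Since $K(u)=1/u+O(|u|/n^2)$ for $|u|\le2n$, we have, in two or three variables,
$$\Sigma\simeq\Sigma^0:=\sum_y\prod_a(z_a-y)^{-1},\qquad\text{and}\qquad\Sigma^0(z,w)=\frac{m(w)-m(z)}{z-w}.$$
By \eqref{eq:mom}, the second and third conditional moments of $M-m$ are $\simeq\gamma\Sigma^0(z,w)$ and $\simeq2\gamma^2\Sigma^0(z,w,v)$. Let $\Nc_z=m(z)+(1-\gamma)\partial_z$. From \eqref{eq:D123},
\begin{align*}
\E'\Delta_3&\simeq-\tfrac13\big[m(1+m^2)+3(1-\gamma)mm'+(1-\tfrac32\gamma+\gamma^2)m''\big]=-\tfrac13\big[\Nc_zY+\tfrac\gamma2m''\big],\\
\E'\Delta_2(z)\Delta_1(w)&\simeq\gamma\,\Nc_z\Sigma^0(z,w).
\end{align*}
By \eqref{eq:l1}, $\langle\Delta_3(z)\rangle\simeq-\frac\gamma3\langle\alpha_w\Nc_z\Sigma^0(z,w)\rangle$. With $q(z,w)=z^2w-z^3/3$, this gives
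\begin{equation}\label{eq:third}
\langle X_3+X_1X_2+\tfrac16X_1^3\rangle\simeq\gamma\big\langle\alpha_{zw}(q\,\Nc_z\Sigma^0(z,w))\big\rangle-\frac{\gamma^2}3\big\langle\alpha_{zwv}(zwv\,\Sigma^0(z,w,v))\big\rangle .
\end{equation}
We have $q(z,w)-q(w,z)=-(z-w)^3/3$ and
$$(z-w)\Nc_z\Sigma^0=1+m(z)m(w)-(1-\gamma)\Sigma^0-Y(z).$$
So the symmetric part of $q\,\Nc_z\Sigma^0$ is
$$-\frac{(z-w)^2}6\big[1+m(z)m(w)-(1-\gamma)\Sigma^0\big]-\frac{q(z,w)Y(z)-q(w,z)Y(w)}{2(z-w)}.$$
By \eqref{eq:l2}, the first term contributes $\frac\gamma3\langle\Lambda\rangle$ to \eqref{eq:third}. In the second term, \eqref{eq:l1} allows us to replace $Y$ by $\gamma\alpha_v\Sigma^0(\cdot,v)$. Together with the last term of \eqref{eq:third}, it contributes
$$-\frac{\gamma^2}6\Big\langle\alpha_{zwv}\sum_y\frac{y(z-w)^2-zw(z+w)+2zwv}{(z-y)(w-y)(v-y)}\Big\rangle .$$
The numerator has the same symmetric part in $(z,w,v)$ as $(y-v)(z-w)^2$. After this replacement the sum does not depend on $v$, so the contribution is zero.

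Combining this with \eqref{eq:diff} and \eqref{eq:second}, we obtain
$$\E F(f_{n-1})-\E F(f_n)=\Big(\frac\gamma3-\frac\gamma2\Big)\frac{\langle\Lambda\rangle}{n^3}+O(n^{-4})=-\frac{\nabla^2u_F(0,1)+o(1)}{3\beta n^3}.$$
Summation over the dimensions larger than $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Put $F^\tau(f)=F(f^\tau)$ and $v_F(\tau)=a_1(F^\tau)$. We show that $u_F$ and $v_F$ are continuous and that
\begin{equation}\label{eq:pde}
\nabla^2u_F=-6\beta\lambda^{-2}v_F\qquad\text{in the sense of distributions.}
\end{equation}
If $F$ is an exponential, then $F^\tau$ is a constant times an exponential, and $u_{F^\tau}(c',\lambda')=u_F(c+\lambda c',\lambda\lambda')$. In this case the claim follows from Proposition \ref{prop:a1}.

Fix $(L,d)$. The exponentials for which $\phi=\phi_0$ outside a compact subset of $(-L,L)$ are stable under products and conjugation. By \eqref{eq:HS}, they generate the same $\sigma$-field as $\Pi_{L,d}$. For any $G$ of type $(L,d)$, \eqref{eq:local} gives, locally uniformly in $\tau$,
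\begin{equation}\label{eq:v}
|v_G(\tau)|\le C\,u_{|G|^2}(\tau)^{1/2}\le C\|G\|_\infty .
\end{equation}

Let $G_k\to G$ boundedly and pointwise. Suppose that each $u_{G_k}$ is continuous and satisfies \eqref{eq:pde}. By \eqref{eq:v} and dominated convergence, \eqref{eq:pde} holds for $G$. The $u_{G_k}$ and their Laplacians are locally uniformly bounded. By the interior gradient estimate for Poisson's equation, the $u_{G_k}$ are equicontinuous, so $u_G$ is continuous. The functional monotone class theorem now gives both properties for every $G$ of type $(L,d)$.

In particular, for any such sequence, the functions $u_{|G_k-G|^2}$ are equicontinuous, and so tend to zero locally uniformly. By \eqref{eq:v}, $v_{G_k}\to v_G$ locally uniformly. A second application of the monotone class theorem shows that every $v_G$ is continuous.

Finally, let $F$ be Lipschitz. Since $(f^\tau)^{[L]}=(f^{[\lambda L]})^\tau$, we have $(F_L)^\tau=(F^\tau)_{\lambda L}$. By \eqref{eq:FL}, applied to $F^\tau$, the functions $u_{F_L}$ and $v_{F_L}$ converge locally uniformly to $u_F$ and $v_F$. So the claim holds for $F$.
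\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (b) is Theorem \ref{thm:main}(i) with $k=1$. So is the upper bound in (a), by Kantorovich--Rubinstein duality. For (c), let $F$ be the indicator that there are exactly $k$ zeros in $(0,\pi s)$. Then $u_F(c,\lambda)=E_\infty(k;\lambda s)$, and Theorem \ref{thm:main} applies.

For the lower bound in (a), suppose that $\liminf n^2W_R(f_n,f_\infty)=0$. Then $a_1(F)=0$ for every bounded $F$ which is Lipschitz for $\|\cdot\|_R$. For $H\in C_c^\infty(\R\times(0,\infty))$, consider
$$F(f)=H\big(m(0),-m'(0)\big)=H\Big(m(0),\sum_yy^{-2}\Big).$$
On $\Pc$ this is a smooth, compactly supported function of $(f'(0),f''(0))$, so it extends to a functional which is Lipschitz for $\|\cdot\|_R$. Each $F^\tau=H(c+\lambda m(0),\lambda^2\sum y^{-2})$ has the same form. By \eqref{eq:pde}, $u_F$ is a bounded harmonic function on the half-plane. It tends to $0$ as $\lambda\to0$, uniformly in $c$, so it vanishes identically. But $\sum y^{-2}>0$ almost surely, so $H$ can be chosen with $u_F(0,1)>0$. This is a contradiction.
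\end{proof}

We close with two questions that the argument leaves open.

\begin{question}
Do the coefficients $a_j$ with $j\ge2$ have a closed form comparable to that of $a_1$?
\end{question}

\begin{question}
Theorem \ref{thm:main} concerns expectations of bounded functionals. Does the expansion also hold pointwise for the correlation functions and spacing densities, for every $\beta>0$?
\end{question}

\end{document}
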